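\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide,enumerate}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{burthm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ecc}{ecc}
\newcommand{\R}{\mathbb R}
\newcommand{\Cr}{\mathcal C^r}
\newcommand{\htop}{h_{top}}
\numberwithin{equation}{section}

\begin{document}

\title[Maximal measures for $\Cr$ maps in any dimension]{Maximal measures and
entropic continuity of Lyapunov exponents for $\Cr$ maps in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Burguet's theorem on the limit entropy of $\Cr$ surface diffeomorphisms
to all $\Cr$ maps, $r>1$, invertible or not, in any dimension. For a sequence of
measures with $u$ positive Lyapunov exponents, the part of the limit along which
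unstable manifolds degenerate contributes at most
$\lambda_1+\dots+\lambda_{u-1}+\lambda_u/r$ to the entropy. This bound is optimal.
Above it we obtain measures of maximal entropy and the entropic continuity of the
exponents. For instance, a $\Cr$ diffeomorphism of a $3$-manifold has a measure of
maximal entropy as soon as
$\htop(f)>\frac1r\max_\pm\lim_n\frac1n\log\|df^{\pm n}\|_\infty$.
\end{abstract}

\maketitle

\section*{Introduction}

The natural way to produce a measure of maximal entropy, or maximal measure, is to
take a limit of invariant measures whose entropies approach the topological entropy.
This works for $\mathcal C^\infty$ maps, because their entropy is upper
semi-continuous \cite{Yom2,New2}. In finite smoothness entropy may be lost in the
limit, and there may be no maximal measure \cite{Mis,Buz}. For $\Cr$ surface
diffeomorphisms Burguet \cite{Bur}, building on Buzzi, Crovisier and Sarig
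\cite{BCS}, showed that neither the maximal entropy nor the corresponding Lyapunov
exponents can be lost above the threshold $\frac1r\lim_n\frac1n\log\|df^n\|_\infty$.

Higher-dimensional versions were obtained recently for $\mathcal C^\infty$ systems
\cite{BLT,DL}. In this paper we find the sharp statement in finite smoothness, for
arbitrary maps in arbitrary dimension. For measures with $u$ positive exponents, the
threshold is the growth rate of volumes in the fractional dimension $u-1+\frac1r$.
This is also the dimension that bounds the set of critical values of a $\Cr$ map
defined on $\R^u$ in the Sard--Federer theorem \cite{Fed,Yom1}, and our main tool is
a parametrized form of that theorem.

\section{Statements}

Let $\mathbf M$ be a closed Riemannian manifold of dimension $d$. For a real number
$r>1$ put $r_0=\lceil r\rceil-1$. A map is called $\Cr$ when it has $r_0$ derivatives
and the last one is $(r-r_0)$-H\"older. As in \cite{Bur}, a sequence of maps
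$f_k:\mathbf M\to\mathbf M$ converges \emph{$\Cr$ weakly} to $f$ when it is $\Cr$
bounded and converges to $f$ in the $\mathcal C^1$ topology. For $r=\infty$ we require
this for every finite $r$, and we put $1/r=0$.

Let $a_1(A)\geq a_2(A)\geq\cdots$ be the singular values of a linear map $A$. For
$s=j+\varsigma$ with $j$ an integer and $0\leq\varsigma\leq1$, the \emph{singular
value function} of \cite{DO} is
$$\omega_s(A)=a_1(A)\cdots a_j(A)\,a_{j+1}(A)^{\varsigma}.$$
It is submultiplicative. If $\lambda_1(x)\geq\dots\geq\lambda_d(x)\geq-\infty$ are the
Lyapunov exponents of $f$, we put
$$\Lambda_s(x)=\lambda_1(x)+\dots+\lambda_j(x)+\varsigma\lambda_{j+1}(x),\qquad
\Lambda_s(f)=\lim_n\frac1n\log\sup_x\omega_s(d_xf^n),$$
and $\Lambda_s(\mu)=\int\Lambda_s\,d\mu$ for an invariant probability measure $\mu$.
Then $\Lambda_s(\mu)\leq\Lambda_s(f)$, and both quantities are upper semi-continuous
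in $(f,\mu)$ for the $\mathcal C^1$ and weak-$*$ topologies.

An invariant measure $\nu$ has \emph{index $u$} when almost every point has exactly
$u$ positive exponents. Fix $u\geq1$. On the bundle of tangent $u$-planes we consider
$$\phi(x,E)=\log\Jac(d_xf|_E),\qquad F(x,E)=(fx,d_xf(E)),$$
where $F$ is defined on the open set $\{\phi>-\infty\}$. Measures on this bundle carry
a hat, which is dropped for their projections on $\mathbf M$. If $\nu$ has index $u$,
we let $\hat\nu^+$ be the distribution of its unstable Oseledets space. This space is
defined on the natural extension when $f$ is not invertible. We have
$\int\phi\,d\hat\nu^+=\Lambda_u(\nu)$. Finally, $\hat\mu$ is \emph{expanding} when it
is carried by
$$\mathcal U=\Big\{(x,E),\ \limsup_n\tfrac1n\log a_u(d_xf^n|_E)>0\Big\}.$$
If $\hat\mu$ is $F$-invariant and expanding and $\mu$ has index $u$, then almost every
$E$ is complementary to the space of non-positive exponents, so that
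$\int\phi\,d\hat\mu=\Lambda_u(\mu)$.

\begin{burthm}[Burguet \cite{Bur}]
Let $(f_k)_k$ be surface diffeomorphisms converging $\Cr$ weakly to a diffeomorphism
$f$. Let $\nu_k$ be ergodic $f_k$-invariant measures of index $1$ with
$\hat\nu_k^+\to\hat\mu$. For every $a>\Lambda_1(f)/r$ there is an invariant
decomposition $\hat\mu=(1-\beta)\hat\mu_0+\beta\hat\mu_1^+$ such that
$$\limsup_kh(\nu_k)\leq\beta h(\mu_1)+(1-\beta)a.$$
\end{burthm}

Three recent results deal with higher dimensions. For $\mathcal C^\infty$
diffeomorphisms, Burguet, Liao and Tong \cite{BLT} prove that the sum of the positive
exponents is entropically continuous above the second largest of the numbers
$\Lambda_0(f),\dots,\Lambda_{d-1}(f)$. For $\mathcal C^\infty$ maps and measures of
index $d$, Delplanque and Li \cite{DL} prove the above inequality with
$a=(d-1)\Lambda_1(f)$. They point out that their $\Cr$ version has an additional error
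term and does not give the continuity of the exponents. For $1<r\leq2$, Luo and Yang
\cite{LY} bound $\limsup_kh(\nu_k)-h(\mu)$ by $\frac1{r-1}$ times the drop in the sum
of the positive exponents. That bound is of a different kind, since it retains the
entropy of $\mu_0$.

From now on we write
$$s=u-1+\tfrac1r,\qquad\text{so that}\qquad
\Lambda_s=\lambda_1+\dots+\lambda_{u-1}+\tfrac1r\lambda_u.$$

\begin{mainthm}
Let $1<r\leq\infty$ and let $(f_k)_k$ be maps of $\mathbf M$ converging $\Cr$ weakly to
a map $f$. Let $\nu_k$ be $f_k$-invariant measures of index $u\geq1$ with
$\hat\nu_k^+\to\hat\mu$.

Then there are $\beta\in[0,1]$ and $F$-invariant probability measures
$\hat\mu_0,\hat\mu_1$ with $\hat\mu=(1-\beta)\hat\mu_0+\beta\hat\mu_1$ such that:
\begin{enumerate}[(1)]
\item $\displaystyle\limsup_kh(\nu_k)\leq\beta h(\mu_1)+(1-\beta)\Lambda_s(\mu_0)$;
\item if $\beta>0$, then $\hat\mu_1$ is expanding, and almost every ergodic component
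$m$ of $\mu_1$ satisfies $h(m)>\Lambda_s(m)$;
\item $\displaystyle\limsup_k\Lambda_u(\nu_k)\geq\beta\int\phi\,d\hat\mu_1$.
\end{enumerate}
\end{mainthm}

Even on surfaces this improves \cite{Bur}, since $a$ is replaced by
$\lambda_1(\mu_0)/r$. In the appendix we derive Burguet's statement, and we show that
the bound (1) is attained for every $u$ and every finite $r$. Item (3) is modelled on
\cite{DL} and is needed only when $f$ has critical points. We turn to the
consequences.

\begin{coro}[Entropic continuity of Lyapunov exponents]\label{c1}
Let $f_k\to f$ $\Cr$ weakly, and let $\nu_k\to\mu$ be $f_k$-invariant measures of index
$u$. Assume that $h(m)>\Lambda_s(m)$ for almost every ergodic component $m$ of $\mu$.
Then $\limsup_kh(\nu_k)\leq h(\mu)$. If moreover $h(\nu_k)\to h(\mu)$ and $\mu$ has
index $u$, then $\Lambda_u(\nu_k)\to\Lambda_u(\mu)$.
\end{coro}

\begin{proof}
It is enough to consider subsequences along which $\hat\nu_k^+$ and $\Lambda_u(\nu_k)$
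converge. If $\beta<1$, then $\mu_0\ll\mu$, so $\Lambda_s(\mu_0)<h(\mu_0)$. Thus (1)
gives $\limsup_kh(\nu_k)\leq h(\mu)$, with strict inequality unless $\beta=1$. If
$\beta=1$ and $\mu$ has index $u$, then (2) and (3) give
$\lim_k\Lambda_u(\nu_k)\geq\Lambda_u(\mu)$. The reverse inequality is the upper
semi-continuity of $\Lambda_u$.
\end{proof}

\begin{coro}[Existence of maximal measures]\label{c2}
Let $f_k\to f$ $\Cr$ weakly, with $\htop(f)>\Lambda_s(f)$. Let $\nu_k\to\mu$ be ergodic
$f_k$-invariant measures with $\liminf_kh(\nu_k)\geq\htop(f)$.
\begin{enumerate}[(a)]
\item If the $\nu_k$ have index $u$, then $\lim_kh(\nu_k)=h(\mu)=\htop(f)$.
\item Assume that $\htop(f)>\Lambda_j(f)$ for all integers $0\leq j\leq d$ other than
$u$, where $j=d$ may be omitted if $f$ is a diffeomorphism. Then $\mu$ and almost all
the $\nu_k$ have index $u$, and $\Lambda_u(\nu_k)\to\Lambda_u(\mu)$. In particular $f$
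has a maximal measure, and $\limsup_k\htop(f_k)\leq\htop(f)$.
\end{enumerate}
\end{coro}

\begin{proof}
(a) Along any subsequence for which $\hat\nu_k^+$ converges, (1) gives
$\htop(f)\leq\beta\htop(f)+(1-\beta)\Lambda_s(f)$. Hence $\beta=1$ and
$\limsup_kh(\nu_k)\leq h(\mu)$.

(b) By Ruelle's inequality an ergodic measure $m$ of index $j$ has
$h(m)\leq\Lambda_j(m)$. For a diffeomorphism it has zero entropy if $j=d$. So $\nu_k$
has index $u$ for large $k$, and (a) applies. Almost every ergodic component of $\mu$
is then maximal, hence of index $u$, and Corollary~\ref{c1} applies. The last two
assertions follow from the variational principle.
\end{proof}

For diffeomorphisms and $r=\infty$, the hypothesis of (b) is the entropy gap condition
of \cite{BLT}. For diffeomorphisms one may also use whichever of $f$ and $f^{-1}$ gives
the better bound. Put
$$\Theta_r(f)=\max_{u,v\geq1,\ u+v\leq d}\
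\min\big\{\Lambda_{u-1+1/r}(f),\ \Lambda_{v-1+1/r}(f^{-1})\big\}\ \geq 0 .$$

\begin{coro}[Diffeomorphisms]\label{c3}
Let $f$ be a $\Cr$ diffeomorphism, with $d\geq2$. If $f_k\to f$ $\Cr$ weakly, then
$\limsup_k\htop(f_k)\leq\max\{\htop(f),\Theta_r(f)\}$. If $\htop(f)>\Theta_r(f)$, then
$f$ has a maximal measure. In dimension three this is the case as soon as
$$\htop(f)>\tfrac1r\max\{\Lambda_1(f),\Lambda_1(f^{-1})\}.$$
\end{coro}

\begin{proof}
Assume that $h_\infty=\limsup_k\htop(f_k)>\Theta_r(f)$. Along a subsequence there are
ergodic measures $\nu_k$ with $h(\nu_k)\to h_\infty$, having $u\geq1$ positive and
$v\geq1$ negative exponents. After inverting the maps if necessary, we have
$\Lambda_s(f)\leq\Theta_r(f)<h_\infty$. Then (1) forces $\beta>0$ and
$h(\mu_1)\geq h_\infty$. This proves the first assertion, and the second one follows by
taking $f_k=f$. If $d=3$, then $u=1$ or $v=1$.
\end{proof}

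We do not settle the critical case $\htop(f)=\Lambda_s(f)$ for diffeomorphisms, which
was raised for surfaces in \cite{Bur}.

\section{Main steps of the proof}

As in \cite{BCS,Bur}, orbits are cut into stretches along which an unstable disc
regularly has bounded geometry, and stretches along which it does not. In higher
dimension such geometric times were introduced by Ben Ovadia and Burguet \cite{BB},
whose construction underlies \cite{BLT,DL}. Our proof differs in three respects.
\begin{itemize}
\item \emph{Weighted charts.} We do not count the pieces of a disc. We add up their
$\Cr$ sizes raised to a power slightly larger than $s$. The growth of this sum is
governed by $\omega_s(df)$, and the proof does not use the Yomdin--Gromov algebraic
lemma.
\item \emph{No error along geometric stretches.} There we follow the disc through its
intrinsic distance, without reparametrizing it. So no term in $\frac1{r-1}$ appears,
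even if $\hat\mu_1$ is not carried by the fastest directions.
\item \emph{Volume instead of conditional measures.} Entropy is bounded by the growth
of an affine disc, following Przytycki \cite{Prz} and Newhouse \cite{New1}. This allows
critical points and zero exponents.
\end{itemize}

\subsection{Reduction to a one-step inequality}
Until Subsection \ref{end} we assume that $r<\infty$. We put $\omega=\omega_s$ and
$\alpha=\min(1,r-1)$. For a $\Cr$ map $g$ on a convex set, its \emph{size} $\|g\|_r$ is
the maximum of $\|dg\|_\infty,\dots,\|d^{r_0}g\|_\infty$ and of the H\"older constant
of $d^{r_0}g$. The map $dg$ is $\alpha$-H\"older with constant at most $\|g\|_r$.

Embed $\mathbf M$ in a Euclidean space, whose dimension we denote by $d$ again. Extend
the maps by composing them with the nearest point projection and multiplying by a
cut-off function. This only adds exponents equal to $-\infty$. So we may assume that
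$f_k$ and $f$ are maps of $\R^d$ of size at most $L$, with $L\geq2$, and that $f_k\to f$
and $df_k\to df$ uniformly. We may also assume that a fixed closed ball $X$ contains
the $1$-neighborhoods of their images. We write $\phi_k$ and $F_k$ for the objects
attached to $f_k$.

For each $N$, the functions $\max(\phi_k,-N)$ converge uniformly to $\max(\phi,-N)$.
Hence $\int\phi\,d\hat\mu\geq\limsup_k\Lambda_u(\nu_k)\geq0$, and
$\phi\in L^1(\hat\mu)$. In particular $F_k\to F$ locally uniformly on an open set of
full $\hat\mu$-measure, so $\hat\mu$ is $F$-invariant. Since
$\log\omega(df)\geq\frac su\phi$ and $\Lambda_s\geq\frac su\Lambda_u$, the functions
$\log\omega(df)$, $\Lambda_s$ and $\lambda_u$ are integrable, and
$\Lambda_s(\mu)\geq0$.

Let $h(x)$ be the entropy of the limit of the empirical measures of $x$ under $f$, and
put $h(x)=0$ if there is no limit. Then $h(m)=\int h\,dm$ for every $f$-invariant
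measure $m$. Fix $\gamma>0$ such that
$$t:=(1+\gamma)s\leq u.$$

\begin{prop}\label{main}
Let $\tau\geq0$ and $\psi=(1+\gamma)\log\omega(df)$. Put
$$\Psi=\max\{\psi,\ \psi-\tau\phi,\ h-\tau\phi\}\ \text{ on }\mathcal U,\qquad
\Psi=\psi\ \text{ elsewhere}.$$
There is a constant $C_0$, depending only on $r,d,\gamma,\tau$, such that
$$\limsup_k\big(h(\nu_k)-\tau\Lambda_u(\nu_k)\big)\leq C_0+\int\Psi\,d\hat\mu.$$
\end{prop}

It is enough to prove this for ergodic $\nu_k$. Indeed, pass to a subsequence realizing
the upper limit, and let $m_k$ be a random ergodic component of $\nu_k$. By Skorokhod's
theorem we may assume, along a further subsequence, that $\hat m_k^+$ converges almost
surely to a random measure with mean $\hat\mu$. We then apply the ergodic case and
Fatou's lemma. This is legitimate because the entropies are bounded and $\Psi$ does not
depend on the measure.

By dominated convergence, we may also fix $\eta>0$ and add $\eta$ to all the singular
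values in the definition of $\psi$. Thus \emph{$\psi$ is now continuous and bounded}.
The constant $C_0$ will not depend on $\eta$.

\subsection{Entropy and volume}
The next lemma is a variant of the estimates of \cite{Prz,New1}. We state it for $f$
and will apply it to $f_k$.

\begin{lem}\label{vol}
Let $\nu$ be an ergodic measure of index $u$, and let $\mathcal N$ be a neighborhood of
$\hat\nu^+$. For all large $n$ there are an affine isometric embedding
$\sigma_0:\R^u\to\R^d$ and a compact set $Y\subset\sigma_0^{-1}X$ such that, with
$\sigma_i=f^i\circ\sigma_0$:
\begin{enumerate}[(a)]
\item $\int_Y\Jac(d_y\sigma_n)\,dy\geq e^{n(h(\nu)-1)}$;
\item for $y\in Y$ and $0\leq i\leq n$ the map $d_y\sigma_i$ is injective, and the
points $\hat y_i=(\sigma_iy,\,d_y\sigma_i(\R^u))$ satisfy
$\frac1n\sum_{l<n}\delta_{\hat y_l}\in\mathcal N$ and
$\sum_{l=i}^{n-1}\phi(\hat y_l)\geq-n$.
\end{enumerate}
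\end{lem}

\begin{proof}
Let $\iota>0$ be small in terms of $r$ and $d$, and put $\Gamma=e^{\iota n}$. We use
the Oseledets theorem for possibly singular matrices, with its tempered bounds
\cite{DF}. Along almost every orbit $(x_l)$ of the natural extension, with
$A_l=d_{x_l}f$, there are splittings $\R^d=E_l\oplus V_l$ with $A_lE_l=E_{l+1}$ and
$A_lV_l\subset V_{l+1}$, where $E_l$ is the unstable space. For large $n$ and
$0\leq i\leq j\leq n$, the following maps have norm at most $\Gamma$: the projections
$\pi_i^E$ and $\pi_i^V$, the map $A_{j-1}\cdots A_i|_{V_i}$, and the inverse of
$A_{j-1}\cdots A_i|_{E_i}$. Choose a compact set $K$ of orbits, of measure larger than
$1/2$, on which this holds for all $n$ beyond a fixed integer. We also require that the
empirical measures of $(x_l,E_l)$ converge to $\hat\nu^+$ uniformly on $K$.

Put $\varrho=\Gamma^{-6/\alpha}$. By Katok's entropy formula \cite{Kat}, there is
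$\delta>0$ such that for large $n$ the initial points of the orbits in $K$ include
$e^{n(h(\nu)-\iota)}$ points that are $(n,\delta)$-separated. We sort them according to
the position of $(x_0,E_0)$. This gives $N=N(r,d)$ and one affine $u$-plane $D$ with
the following property. For a proportion at least $\Gamma^{-N}$ of these orbits,
$D=\{x_0+v+T(v),\ v\in E_0\}$, where $T:E_0\to V_0$ is affine,
$|T(0)|\leq\varrho\Gamma^{-4}$ and $\|dT\|\leq\Gamma^{-6}$. Consider such an orbit, and
let
$$D_x=\{y\in D,\ |f^ly-x_l|\leq\varrho\text{ for }0\leq l\leq n\}.$$

Let $j\leq n$. Given vectors $w_l$, $z\in V_0$ and $e\in E_j$, the linear problem
$$v_{l+1}=A_lv_l+w_l\quad(0\leq l<j),\qquad\pi_0^Vv_0=z,\qquad\pi_j^Ev_j=e$$
has a unique solution. It is obtained by solving forward in $V$ and backward in $E$.
Its supremum norm is at most $(n+2)\Gamma^2\leq\Gamma^3$ times that of the data.

Take $j=n$ and $|e|\leq\varrho\Gamma^{-4}$, and substitute
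$w_l=f(x_l+v_l)-x_{l+1}-A_lv_l$ and $z=T(\pi_0^Ev_0)$. On the ball
$\max_l|v_l|\leq\varrho$ these data are $\Gamma^{-5}$-Lipschitz functions of $v$. We
therefore get a $\Gamma^{-2}$-contraction of this ball into itself. Its fixed point
gives $y\in D_x$ with $\pi_n^E(f^ny-x_n)=e$. Hence the $u$-volume of $f^nD_x$ is at
least a constant times $(\varrho\Gamma^{-5})^u$. The sets $D_x$ are disjoint once
$2\varrho<\delta$. Let $\sigma_0$ parametrize $D$, and let $Y$ be the preimage of their
union. Then (a) holds if $\iota$ is small enough.

Now let $y\in D_x$, $j\leq n$ and $e\in E_j$. Substitute $w_l=(d_{f^ly}f-A_l)v_l$ and
$z=dT(\pi_0^Ev_0)$. We again get a $\Gamma^{-2}$-contraction. For zero $w$ and $z$ the
solution has norm at most $\Gamma|e|$ and ends at $e$. So we obtain a vector $v_0$
tangent to $D$, depending linearly on $e$, whose iterates $v_l=d_yf^l(v_0)$ satisfy
$$\max_{l\leq j}|v_l|\leq2\Gamma|e|,\qquad|v_j-e|\leq2|e|/\Gamma.$$
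Thus $d_yf^j(T_yD)$ is a $u$-plane at distance $O(1/\Gamma)$ from $E_j$. Taking $j=n$,
we see that $df^{n-i}$ multiplies the norms of vectors of $d_yf^i(T_yD)$ by at least
$(4\Gamma)^{-1}$. This proves (b).
\end{proof}

\subsection{Charts and geometric times}
Let $I=[-1,1]^u$. A \emph{disc} is a $\Cr$ map $\sigma:2I\to\R^d$. It is
\emph{$c$-regular} when $|\sigma(z)-\sigma(z')|\geq c\|\sigma\|_r|z-z'|$ for all
$z,z'\in2I$. Let $\mathcal E$ be an ellipsoid, that is, the image of the unit ball by an
invertible matrix $A$. We put $\omega(\mathcal E)=\omega(A)$, and we say that $\sigma$
is \emph{$\mathcal E$-bounded} when $\|A^{-1}\sigma\|_r\leq1$. A
\emph{reparametrization} is a $\Cr$ map $\theta:2I\to2I$ with
$\|d\theta\|_\infty\leq1$. A finite family $\Theta$ of reparametrizations \emph{covers}
$Z\subset I$ when $Z\subset\bigcup_{\theta\in\Theta}\theta(I)$. We often write
$\sigma\theta$ for $\sigma\circ\theta$.

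\begin{prop}[Reparametrization Lemma]\label{rep}
There are $C_1\geq1$ and $0<c_1\leq1$, depending only on $r,d,\gamma$, with the
following property. For every $\mathcal E$-bounded disc $\sigma$ and every
$\epsilon>0$, there is a family $\Theta$ covering $I$ such that
$$\sum_{\theta\in\Theta}\|\sigma\theta\|_r^{\,t}\leq C_1\,\omega(\mathcal E)^{1+\gamma}.$$
Moreover, each $\theta\in\Theta$ satisfies $\|d\theta\|_\infty\leq1/2$, and either
$\|\sigma\theta\|_r\leq\epsilon$ or $\sigma\theta$ is $c_1$-regular.
\end{prop}

The proof is given in Section \ref{sec3}. Put $c=c_1/2$ and $C_2=2^uC_1$. Let
$\sigma_0:\R^u\to\R^d$ be an affine isometric embedding, let
$\sigma_i=f_k^i\circ\sigma_0$, and let $0<\epsilon<1$. The \emph{weight} at time $i$ of
a $\Cr$ map $\xi:2I\to\R^u$ is
$$w_i(\xi)=\big(\|\sigma_i\xi\|_r/\epsilon\big)^t.$$
We call $\xi$ an \emph{$i$-chart} when $w_i(\xi)\leq1$ and
$\|d(\sigma_l\xi)\|_\infty\leq2^{l-i}\epsilon$ for $0\leq l\leq i$. The time $i$ is
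\emph{geometric} for $y\in\R^u$ when there is an $i$-chart $\xi$ with $\xi(0)=y$ and
\begin{equation}\label{geo}
|\sigma_i\xi(z)-\sigma_i\xi(z')|\geq c\epsilon|z-z'|\qquad\text{for all }z,z'\in2I.
\end{equation}
The time $0$ is geometric for every $y$. If $i$ is geometric for $y$ and $l\leq i$, the
definitions give
\begin{equation}\label{exp}
a_u\big(d_{\sigma_ly}f_k^{\,i-l}|_{d_y\sigma_l(\R^u)}\big)\geq c\,2^{i-l}.
\end{equation}

\begin{lem}\label{step}
There is $\epsilon$ such that the following holds for all large $k$ and all
$\sigma_0$. Let $\xi$ be an $i$-chart and $x\in\sigma_i\xi(I)$. Then there is a family
$\Theta$ covering $I$ with
$$\sum_{\theta\in\Theta}w_{i+1}(\xi\theta)\leq C_2\,e^{\psi(x)}w_i(\xi).$$
For each $\theta\in\Theta$, either $\xi\theta$ is an $(i+1)$-chart, or
$w_{i+1}(\xi\theta)>1$ and $i+1$ is geometric for every point of $\xi\theta(I)$.
\end{lem}

\begin{proof}
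Let $\rho=\|\sigma_i\xi\|_r\leq\epsilon$. If $\rho=0$, homotheties of ratio $1/2$ will
do. Otherwise put $A=d_xf$. By the chain rule there is $C=C(r,d)$ with
$$\|(f_k-A)\circ\sigma_i\xi\|_r\leq
\big(\|df_k-df\|_\infty+CL\epsilon^\alpha\big)\rho\leq\eta\rho,$$
provided that $\epsilon$ is small and $k$ is large. So $\sigma_{i+1}\xi$ is bounded
with respect to an ellipsoid with semi-axes $2\rho(a_l(A)+\eta)$, $1\leq l\leq d$.
Proposition \ref{rep} gives $\Theta$ and the bound on the weights.

As $\|d\theta\|_\infty\leq1/2$, we have
$\|d(\sigma_l\xi\theta)\|_\infty\leq2^{l-i-1}\epsilon$ for $l\leq i$. Hence $\xi\theta$
is an $(i+1)$-chart unless $\rho':=\|\sigma_{i+1}\xi\theta\|_r>\epsilon$. In that case
$\sigma_{i+1}\xi\theta$ is $c_1$-regular. Then for every $z_0\in I$ the map
$z\mapsto\xi\theta(z_0+\frac{\epsilon}{2\rho'}z)$ is an $(i+1)$-chart satisfying
\eqref{geo}.
\end{proof}

We fix this $\epsilon$. Define a pseudo-distance on $\R^u$ as the infimum of the
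lengths of the $\sigma_i$-images of the paths joining two points. Let $\diam_i$ be the
corresponding diameter. Clearly $\diam_{i+1}\leq L\diam_i$.

\begin{lem}\label{sheet}
Assume that $i$ is geometric for some $y\in Z$ and that $\diam_iZ<c\epsilon$. Then
$Z\subset\xi(I)$ for some $i$-chart $\xi$, and $\diam_iZ\leq c^{-1}\diam\sigma_i(Z)$.
\end{lem}

\begin{proof}
Take $\xi$ as in \eqref{geo}. It is a local diffeomorphism, so a path from $y$ that
leaves $\xi(I)$ must meet $\xi(\partial I)$. By \eqref{geo} the image of such a path
has length at least $c\epsilon$. Hence $Z\subset\xi(I)$. The pseudo-distance between
$\xi(z)$ and $\xi(z')$ is at most $\epsilon|z-z'|$, and we use \eqref{geo} again.
\end{proof}

\subsection{Choice of the scales}\label{scales}
Choose $B\geq1$ such that, for all $\ell\geq1$, the cube $I$ is a union of at most
$e^{B\ell}$ cubes of diameter less than $cL^{-\ell}$. Put $J=\lceil B\rceil$. Starting
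from $M_1=1$, we make the following choices for $j=1,\dots,J$ in turn.
\begin{enumerate}[(i)]
\item Put $\delta_j=c\epsilon L^{-M_j}/2$. Let $Q$ be a finite partition of $X$ of
diameter at most $c\delta_j/2$, with $\mu$-null boundary. For an integer $m_j$ put
$$P_j=\bigvee_{l=0}^{m_j}f^{-l}Q,\qquad
p(A)=\frac{\mu(A)}2+\frac1{2\,\sharp P_j}\quad(A\in P_j),\qquad
\chi_j(x)=-\frac{\log p(P_j(x))}{m_j}.$$
By the Shannon--McMillan theorem we can choose $m_j$ so that
$\int(\chi_j-h)^+d\mu\leq1$. Put $H_j=\sup\chi_j+\sup|\psi|$.
\item Let $U(l)$ be the compact set of pairs $(x,E)$ with $x\in X$ and
$a_u(d_xf^l|_E)\geq(3/2)^l$. A point lying in infinitely many $U(l)$ belongs to
$\mathcal U$. So there is $l_j\geq1$ such that the $\hat\mu$-integral of
$H_j+\tau|\phi|$ over $\bigcup_{l\geq l_j}U(l)\setminus\mathcal U$ is at most $1$. We
also require that $c2^l-1\geq(3/2)^l$ for $l\geq l_j$.
\item The discs $\sigma_{i+1}\xi\theta$ of Lemma \ref{step} have size at most
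$\epsilon(C_2e^{\sup\psi})^{1/t}$. So there is $N_j$ such that $\xi\theta(I)$ is always
a union of $N_j$ sets with $\diam_{i+1}\leq\delta_j$. Put $\Xi_j=N_jm_j\,\sharp P_j$.
\item Choose an integer $M_{j+1}>\max\{M_j,\ \log\Xi_j,\ l_jH_j+\tau u\log(1/c)\}$.
\end{enumerate}
Let $U_j$ be the union of the sets $U(l)$ for $l_j\leq l\leq l_j+M_{j+1}$. It is
compact, and $\phi$ is finite and continuous on it. Define
$$\Phi_j=\max\{\psi,\ \psi-\tau\phi,\ \chi_j-\tau\phi\}\ \text{ on }U_j,\qquad
\Phi_j=\psi\ \text{ elsewhere}.$$
By (i) and (ii) we have $\int\Phi_j\,d\hat\mu\leq\int\Psi\,d\hat\mu+2$. The function
$\Phi_j$ is bounded, and it is upper semi-continuous at $\hat\mu$-almost every point.
Hence $\hat\mu$ has an open neighborhood $\mathcal N_0$ such that
\begin{equation}\label{nbhd}
\int\Phi_j\,d\zeta\leq\int\Psi\,d\hat\mu+3\qquad
\text{for all }\zeta\in\mathcal N_0\text{ and }j\leq J.
\end{equation}
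We now take $k$ so large that Lemma \ref{step} applies, that
$\hat\nu_k^+\in\mathcal N_0$, and that for all $j\leq J$:
\begin{itemize}
\item $\diam f_k^l(A)\leq c\delta_j$ for $A\in P_j$ and $0\leq l\leq m_j$;
\item $\|df_k^l-df^l\|_\infty\leq1$ for $l\leq l_j+M_{j+1}$;
\item $|\phi_k-\phi|\leq1$ on $U_j$.
\end{itemize}
We apply Lemma \ref{vol} to $f_k$, to $\nu_k$ and to the open set
$\mathcal N=\{\zeta\in\mathcal N_0,\ \int\phi_k\,d\zeta<\Lambda_u(\nu_k)+1\}$. This
gives $\sigma_0$ and $Y$ for every large $n$.

\subsection{Bounding the volume}
For $G\subset\{0,\dots,n\}$, let $Y_G$ be the set of points of $Y$ whose set of
geometric times in $[0,n]$ is $G$. At most $2^n$ of these sets are nonempty. Fix one of
them.

A \emph{gap} is an interval between two consecutive elements of $G$. There is $j\leq J$
such that the gaps with length in $(M_j,M_{j+1}]$ have total length at most $n/J$. We
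fix this $j$ and call these gaps \emph{medium}. The gaps longer than $M_{j+1}$ split
$G$ into $R\leq1+n/M_{j+1}$ groups. The interval $[b',b]$ from the first to the last
element of a group is called a \emph{run}. Put
$$\Phi(l,y)=\begin{cases}
\max(\psi,\chi_j)(\sigma_ly)&\text{if }b'\leq l<b\text{ for some run }[b',b],\\
\psi(\sigma_ly)&\text{otherwise}.\end{cases}$$
For $Z\subset\R^u$ and $0\leq i\leq n$, let
$$W_i(Z)=\int_{Z\cap Y_G}\exp\Big(-\sum_{l=i}^{n-1}\Phi(l,y)\Big)\Jac(d_y\sigma_n)\,dy.$$
This is understood as an upper integral, so no question of measurability arises.

\begin{lem}\label{cover}
We have $W_0(Y)\leq C'(e^2C_2)^n$, where $C'$ does not depend on $n$ or $G$.
\end{lem}

\begin{proof}
Let $D_i$ be the least constant such that $W_i(\xi(I))\leq D_iw_i(\xi)$ for all
$i$-charts $\xi$. As $t\leq u$, the area formula gives $D_n\leq2^u$. Let $N(i,i')$ be
the total length of the medium gaps contained in $[i,i']$.

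\smallskip
\emph{First step: along a run.} Let $i\in G$ belong to the run $[b',b]$, and let
$Z\subset Y_G$ satisfy $\diam_iZ\leq\delta_j$. We claim that
\begin{equation}\label{run}
W_i(Z)\leq m_j\,\sharp P_j\;e^{BN(i,b)}D_b.
\end{equation}
Let $y\in Z$. Split the sum of $m_j\chi_j(\sigma_ly)$ over $i\leq l<b$ according to the
residue of $l$ modulo $m_j$. The smallest of the $m_j$ partial sums is at most their
average. So for some residue class $\mathcal R$ of $[i,b)$ we have
$$\exp\Big(-\sum_{l=i}^{b-1}\Phi(l,y)\Big)\leq\prod_{l\in\mathcal R}p(P_j(\sigma_ly)).$$
Sort the points of $Z$ according to this residue and to the atoms $P_j(\sigma_ly)$ for
$l\in\mathcal R\cup\{i\}$. The product above is constant on each class. Since
$\sum_Ap(A)=1$, its sum over the classes is at most $m_j\,\sharp P_j$. It remains to
show that each class $Z'$ satisfies $W_b(Z')\leq e^{BN(i,b)}D_b$.

By the choice of $k$, we have $\diam\sigma_l(Z')\leq c\delta_j$ for all $l\in[i,b]$.
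Consider a gap $[l,l+\ell]\subset[i,b]$ and a set $Z''\subset Z'$ with
$\diam_lZ''\leq\delta_j$. If $\ell\leq M_j$, then $\diam_{l+\ell}Z''<c\epsilon$, and
Lemma \ref{sheet} improves this to $\diam_{l+\ell}Z''\leq\delta_j$. If the gap is
medium, we first use an $l$-chart containing $Z''$ to cut it into at most $e^{B\ell}$
sets with $\diam_l<c\epsilon L^{-\ell}$. The same argument then applies to each of
them. So $Z'$ is a union of at most $e^{BN(i,b)}$ sets with $\diam_b\leq\delta_j$. By
Lemma \ref{sheet} each of them lies in $\xi(I)$ for a $b$-chart $\xi$, and
$w_b(\xi)\leq1$. This proves \eqref{run}.

\smallskip
\emph{Second step: the induction.} Let $\xi$ be an $i$-chart with $i<n$. Apply Lemma
\ref{step} at a point $x$ where $\psi$ is minimal on $\sigma_i\xi(I)$. As
$\Phi(i,y)\geq\psi(\sigma_iy)$, we get
$$W_i(\xi(I))\leq e^{-\psi(x)}\sum_{\theta\in\Theta}W_{i+1}(\xi\theta(I)).$$
If $\xi\theta$ is an $(i+1)$-chart, its term in the sum is at most
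$D_{i+1}w_{i+1}(\xi\theta)$. Otherwise $w_{i+1}(\xi\theta)>1$, and the term vanishes
unless $i+1\in G$. If $i+1\in G$ lies in the run $[b',b]$, then by (iii) and
\eqref{run} the term is at most $\Xi_je^{BN(i+1,b)}D_b$. Therefore
$$D_i\leq C_2\max\big\{D_{i+1},\ \Xi_j\,e^{BN(i+1,b)}D_b\big\},$$
where the second entry is present only when $i+1\in G$. Let $R(i)$ be the number of
runs that end strictly after $i$. In the second entry we have $R(b)\leq R(i)-1$. So
downward induction gives
$$D_i\leq2^u\,C_2^{\,n-i}\,\Xi_j^{R(i)}\,e^{BN(i,n)}.$$
We have $BN(0,n)\leq n$, and $\Xi_j^R\leq\Xi_je^n$ by (iv). Finally $Y$ is covered by
the sets $\xi(I)$ for a bounded number of $0$-charts $\xi(z)=y+\epsilon z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $y\in Y_G$. Let $T$ be the set of times $l$ such that $b'\leq l\leq b-l_j$ for some
run $[b',b]$. If $l\in T$, there is a geometric time in $[l+l_j,\,l+l_j+M_{j+1}]$. By
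\eqref{exp}, (ii) and the choice of $k$, we get $\hat y_l\in U_j$. Hence
$$\Phi(l,y)\leq\Phi_j(\hat y_l)+\tau\big(\phi_k(\hat y_l)+1\big)\qquad(l\in T).$$
For $l\notin T$ we have $\Phi(l,y)\leq\Phi_j(\hat y_l)$, except for at most $l_j$ times
in each run. At those times the excess is at most $H_j$.

Each maximal interval $[i,i')$ of $[0,n)\setminus T$ ends at the beginning of a run or
at $n$. The sum of $\phi_k(\hat y_l)$ over it is at least $u\log c$ in the first case,
by \eqref{exp}. It is at least $-n$ in the second case, by Lemma \ref{vol}(b). By the
definition of $\mathcal N$, it follows that
$$\sum_{l\in T}\phi_k(\hat y_l)\leq n\big(\Lambda_u(\nu_k)+2\big)+Ru\log(1/c).$$
Together with \eqref{nbhd} and (iv), these estimates give
$$\sum_{l=0}^{n-1}\Phi(l,y)\leq
n\Big(\int\Psi\,d\hat\mu+\tau\Lambda_u(\nu_k)+4+3\tau\Big)+M_{J+1}.$$
We insert this in Lemma \ref{cover}, sum over $G$, and compare with Lemma \ref{vol}(a).
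Letting $n\to\infty$, we obtain the proposition with $C_0=\log C_2+8+3\tau$.
\end{proof}

\subsection{Proof of the Main Theorem}\label{end}
Pass to a subsequence along which $h(\nu_k)$ converges to its upper limit $h_\infty$
and $\Lambda_u(\nu_k)$ converges to some $\Lambda_\infty\geq0$. Let $\bar\phi$ be the
Birkhoff average of $\phi$ under $F$. It is positive almost everywhere on $\mathcal U$.

Apply Proposition \ref{main} to the iterates $f_k^q\to f^q$ and divide by $q$. The lifts
$\hat\nu_k^+$ and the constant $C_0$ are unchanged, the set $\mathcal U$ does not grow,
and $h(x)$ is multiplied by $q$ almost everywhere. By the theorems of Kingman and
Birkhoff, $\frac1q\log\omega(df^q)\to\Lambda_s$ and
$\frac1q\sum_{l<q}\phi\circ F^l\to\bar\phi$ in $L^1(\hat\mu)$. Let $q\to\infty$ and then
$\gamma\to0$. With $g=h-\Lambda_s$ we obtain
\begin{equation}\label{key}
h_\infty\leq\tau\Lambda_\infty+\Lambda_s(\mu)
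+\int_{\mathcal U}(g-\tau\bar\phi)^+\,d\hat\mu\qquad\text{for all }\tau\geq0.
\end{equation}
Since $\lambda_u$ is integrable, \eqref{key} extends to $r=\infty$ by a passage to the
limit.

If $\Lambda_\infty=0$, then $h_\infty=0\leq\Lambda_s(\mu)$ by Ruelle's inequality, and
we take $\beta=0$. Otherwise let $\tau\geq0$ be the least number such that
$$\int_{\mathcal U\cap\{g>\tau\bar\phi\}}\bar\phi\,d\hat\mu\leq\Lambda_\infty.$$
Let $\varrho$ be equal to $1$ on $\mathcal U\cap\{g>\tau\bar\phi\}$, to a constant
$\kappa\in[0,1]$ on $\mathcal U\cap\{g=\tau\bar\phi\}$, and to $0$ elsewhere. If
$\tau=0$ we take $\kappa=0$. If $\tau>0$, its minimality allows us to choose $\kappa$
with $\int\varrho\bar\phi\,d\hat\mu=\Lambda_\infty$. The function $\varrho$ is
$F$-invariant. Put $\beta\hat\mu_1=\varrho\hat\mu$ and
$(1-\beta)\hat\mu_0=(1-\varrho)\hat\mu$. Then (2) and (3) hold by construction, and
\eqref{key} becomes
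$$h_\infty\leq\Lambda_s(\mu)+\int\varrho g\,d\hat\mu
=\beta h(\mu_1)+(1-\beta)\Lambda_s(\mu_0).$$
This is (1). \qed

\section{The Reparametrization Lemma}\label{sec3}

We now prove Proposition \ref{rep}. There are two stages. We first replace an
ellipsoid by balls, and we then treat the nearly critical part of a disc. Unless stated
otherwise, $C$ denotes constants that depend only on $r,d,\gamma$.

\subsection{Elementary reparametrizations}
Let $0<\delta\leq1/2$. Any set $Z\subset I$ is covered by at most $C\delta^{-u}$
homotheties $\theta(z)=z_0+\delta z$ with $z_0\in Z$. If $\|p\|_r\leq1$, then
$\|p\theta\|_r\leq\delta$, and
\begin{equation}\label{gain}
\|d_{z_0}p\|\leq\delta^\alpha\quad\Longrightarrow\quad
\|p\theta\|_r\leq C\delta^{1+\alpha}.
\end{equation}
Indeed $\|dp\|\leq C\delta^\alpha$ on $\theta(2I)$, and the other terms in the size gain
a factor $\delta^{\min(2,r)}$. This gain will suffice because $\alpha>1-1/r$, that is,
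\begin{equation}\label{room}
s+\alpha>u.
\end{equation}
We also use that $\|p\theta\|_r\leq C\|p\|_r$ whenever $\|\theta\|_r\leq1$.

\begin{lem}\label{ift}
Let $1\leq j\leq u$ and $0<\kappa\leq1$. There are $C_\kappa$ and
$\lambda=\lambda_\kappa\in(0,1]$ with the following property. If $p:2I\to\R^j$ satisfies
$\|p\|_r\leq1$, then $\{z\in I,\ a_j(d_zp)\geq\kappa\}$ is covered by at most $C_\kappa$
reparametrizations $\theta$ such that
$$\|\theta\|_r\leq1,\qquad p\theta(z)=p\theta(0)+\lambda(z_1,\dots,z_j).$$
\end{lem}

\begin{proof}
Let $z_0$ be in this set. Let $\Pi$ be the orthogonal projection onto
$\ker d_{z_0}p\simeq\R^{u-j}$, and put $H=(p,\Pi)$. Then $\|H\|_r\leq2$ and
$\|(d_{z_0}H)^{-1}\|\leq1/\kappa$. By the inverse function theorem, $H$ has a local
inverse on a ball around $H(z_0)$. The radius of this ball and the size of the inverse
are controlled by $\kappa$, $r$ and $d$. For $\lambda$ small in terms of these, put
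$\theta(z)=H^{-1}(H(z_0)+\lambda z)$. This map has the required properties, and
$\theta(I)$ contains the ball of radius $\lambda/2$ around $z_0$. Now let $z_0$ range
over a maximal $\lambda/2$-separated subset.
\end{proof}

\subsection{From ellipsoids to balls}

\begin{lem}\label{round}
For every $\mathcal E$-bounded disc $\sigma$ there is a family $\Theta$ covering $I$
with $\sum_{\theta\in\Theta}\|\sigma\theta\|_r^{\,t}\leq C\omega(\mathcal E)^{1+\gamma}$.
\end{lem}

\begin{proof}
Let $e_1\geq\dots\geq e_d$ be the semi-axes of $\mathcal E$, and put
$\ecc\mathcal E=\prod_{i<u}(e_i/e_u)\geq1$. We will choose constants
$1=K_1\leq K_2\leq\dots\leq K_u$ for which the following holds.

\smallskip
\emph{Claim. If $e_1>K_ue_u$, there are a family $\Theta$ covering $I$ and ellipsoids
$\mathcal E_\theta$ such that $\sigma\theta$ is $\mathcal E_\theta$-bounded,
$\ecc\mathcal E_\theta\leq\frac12\ecc\mathcal E$, and
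$\sum_\theta\omega(\mathcal E_\theta)^{1+\gamma}\leq\omega(\mathcal E)^{1+\gamma}$.}
\smallskip

We apply the claim repeatedly. The process stops because $\ecc\geq1$. At the end every
ellipsoid satisfies $e_1\leq K_ue_u$. The corresponding disc then has
$\|\cdot\|_r^{\,s}\leq e_1^s\leq K_u^s\,\omega$, and the lemma follows.

To prove the claim, let $j$ be the least index with $e_1>K_{j+1}e_{j+1}$. Then
$1\leq j\leq u-1$ and $e_1\leq K_je_j$. We choose numbers $\delta$ and $K$ in terms of
$K_j$, and we then set $K_{j+1}=\max(K_j,\delta^{-\alpha},K)$. Let
$\sigma^1,\dots,\sigma^d$ be the coordinates of $\sigma$ along the axes of
$\mathcal E$. The two maps
$$p=e_1^{-1}(\sigma^1,\dots,\sigma^j),\qquad p'=(\sigma^i/e_i)_{i>j}$$
have size at most $1$.

\smallskip
\emph{Points where $a_j(dp)\leq\delta^\alpha$.} We cover them by $C\delta^{-u}$
homotheties $\theta$ of ratio $\delta$ centred at such points. At each centre $z_0$
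there is a unit vector $v\in\R^j$ with $\|d_{z_0}\langle v,p\rangle\|\leq\delta^\alpha$.
By \eqref{gain}, the disc $\sigma\theta$ is bounded with respect to an ellipsoid
$\mathcal E_\theta$ with semi-axes
$$C\delta\cdot(\underbrace{e_1,\dots,e_1}_{j-1},\ \delta^\alpha e_1,\
e_{j+1},\dots,e_d).$$
They are in decreasing order because $K_{j+1}\geq\delta^{-\alpha}$. As $j<u$, we get
$$\omega(\mathcal E_\theta)\leq CK_j^j\delta^{s+\alpha}\omega(\mathcal E),\qquad
\ecc\mathcal E_\theta\leq K_j^j\delta^\alpha\ecc\mathcal E.$$
By \eqref{room} we can fix $\delta$ so small that $\ecc$ is at least halved and these
ellipsoids contribute at most $\frac12\omega(\mathcal E)^{1+\gamma}$ to the sum.

\smallskip
\emph{Points where $a_j(dp)>\delta^\alpha$.} Apply Lemma \ref{ift} with
$\kappa=\delta^\alpha$. Compose each resulting map with the affine maps that contract
the first $j$ variables by a factor $K\geq2$ and leave the others unchanged. We obtain
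at most $CC_\kappa K^j$ reparametrizations $\theta$ covering these points, with
$\|p\theta\|_r\leq1/K$ and $\|p'\theta\|_r\leq C$. So we may take $\mathcal E_\theta$
with semi-axes
$$C\cdot(\underbrace{e_1/K,\dots,e_1/K}_{j},\ e_{j+1},\dots,e_d).$$
They are in decreasing order because $K_{j+1}\geq K$. Hence
$$\omega(\mathcal E_\theta)\leq CK_j^jK^{-j}\omega(\mathcal E),\qquad
\ecc\mathcal E_\theta\leq K_j^jK^{-j}\ecc\mathcal E.$$
Since $K^jK^{-j(1+\gamma)}\to0$, we can fix $K$ so large that $\ecc$ is at least halved
and these ellipsoids also contribute at most $\frac12\omega(\mathcal E)^{1+\gamma}$.
\end{proof}

\subsection{The nearly critical part of a disc}

\begin{lem}\label{sard}
There is $0<c_1\leq1$, depending only on $r,d,\gamma$, such that for every disc $\sigma$
there is a family $\Theta'\cup\Theta''$ covering $I$ with the following properties:
\begin{itemize}
\item $\sum_{\theta\in\Theta'}\|\sigma\theta\|_r^{\,t}\leq\frac12\|\sigma\|_r^{\,t}$;
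\item $\sum_{\theta\in\Theta''}\|\sigma\theta\|_r^{\,t}\leq C\|\sigma\|_r^{\,t}$, and
$\sigma\theta$ is $c_1$-regular for every $\theta\in\Theta''$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $\|\sigma\|_r=1$. We choose two small numbers, first $\delta_0$ and
then $\delta$, and we distinguish three kinds of points. When $u=1$ the first kind is
absent and the condition on $a_{u-1}$ is dropped.

\smallskip
\emph{Points where $a_{u-1}(d\sigma)\leq\delta_0^\alpha$.} Cover them by
$C\delta_0^{-u}$ homotheties $\theta$ of ratio $\delta_0$ centred at such points. At
each centre, $d\sigma$ has norm at most $\delta_0^\alpha$ after projection orthogonally
to some $(u-2)$-plane. By \eqref{gain}, the disc $\sigma\theta$ is bounded with respect
to an ellipsoid having $u-2$ semi-axes equal to $C\delta_0$ and all the others equal to
$C\delta_0^{1+\alpha}$. For this ellipsoid $\omega\leq C\delta_0^{s+\alpha}$. We apply
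Lemma \ref{round} to each of these discs and put the resulting maps in $\Theta'$. Their
total contribution is at most $C\delta_0^{s+\alpha-u}$. By \eqref{room} we can fix
$\delta_0$ so that this is at most $1/4$. From now on $C$ may also depend on
$\delta_0$, but not on $\delta$.

\smallskip
\emph{Points where $a_{u-1}(d\sigma)>\delta_0^\alpha$ and
$a_u(d\sigma)\leq\delta^r$.} By the Cauchy--Binet formula, at each such point some
coordinate projection $\pi:\R^d\to\R^{u-1}$ satisfies $a_{u-1}(\pi\,d\sigma)\geq1/C$.
Apply Lemma \ref{ift} to each $\pi\sigma$. We get at most $C$ reparametrizations
$\theta_0$ covering these points, for which $p=\sigma\theta_0$ satisfies
$$\|p\|_r\leq C,\qquad\pi p(z)=\pi p(0)+\lambda z',\qquad z=(z',z_u),$$
with $\lambda\geq1/C$. When $u=1$ we simply take $p=\sigma$. If $\theta_0(z)$ is a point
of the present kind, there is a unit vector $v=(v',v_u)$ with
$|d_zp(v)|\leq\delta^r$. Then $|v'|\leq\delta^r/\lambda$. So for small $\delta$ the
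point $z$ belongs to
$$Z=\{z\in I,\ |\partial_up(z)|\leq C\delta^r\}.$$

To cover $Z$ we apply in the last variable the argument that Burguet uses for curves
\cite{Bur0,Bur}. Cover $I$ by $C\delta^{-r(u-1)-1}=C\delta^{-rs}$ boxes
$$\bar z+[-\delta^r,\delta^r]^{u-1}\times[-\delta,\delta],\qquad\bar z\in I.$$
Let $P$ be the Taylor polynomial of degree $r_0-1$ of $\partial_up(\bar z',\cdot)$ at
$\bar z_u$. As $r\alpha\geq r-1$, on the box enlarged three times we have
\begin{equation}\label{taylor}
|\partial_up(z)-P(z_u)|\leq C\delta^{r-1}.
\end{equation}
So the points of $Z$ in the box satisfy $|P(z_u)|\leq C\delta^{r-1}$. This polynomial
inequality defines a bounded number of closed intervals
$\Delta\subset[\bar z_u-\delta,\bar z_u+\delta]$. For each of them let $\theta_1$ be the
natural affine map from $I$ onto $(\bar z'+[-\delta^r,\delta^r]^{u-1})\times\Delta$. It
is a reparametrization if $\delta\leq1/3$.

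Since $P$ has bounded degree, we still have $|P|\leq C\delta^{r-1}$ on the interval with
the same centre as $\Delta$ and twice its length. By \eqref{taylor}, all the first
derivatives of $p\theta_1$ are at most $C\delta^r$ on $2I$. As
$\|d\theta_1\|\leq\delta$, the H\"older constant of $d^{r_0}(p\theta_1)$ is also at most
$C\delta^r$. The Landau--Kolmogorov inequality then gives
$\|p\theta_1\|_r\leq C\delta^r$. We put the maps $\theta_0\theta_1$ in $\Theta'$. They
contribute at most
$$C\delta^{-rs}\delta^{rt}=C\delta^{rs\gamma},$$
and we fix $\delta$ so that this is at most $1/4$.

\smallskip
\emph{Points where $a_u(d\sigma)>\delta^r$.} Let $\Theta''$ be a cover of these points
by homotheties centred at such points. We take their ratio $\delta'$ so small, in terms
of $\delta$, that $d\sigma$ varies by at most $\delta^r/2$ on each set $\theta(2I)$.
Their number is bounded in terms of $r,d,\gamma$. We have
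$\|\sigma\theta\|_r\leq\delta'$ and
$|\sigma\theta(z)-\sigma\theta(z')|\geq\frac12\delta^r\delta'|z-z'|$ for all
$z,z'\in2I$. So we may take $c_1=\delta^r/2$.
\end{proof}

\subsection{Conclusion}
Let $\sigma$ be $\mathcal E$-bounded. We first cover $I$ by homotheties of ratio $1/2$.
This ensures that all later compositions satisfy $\|d\theta\|_\infty\leq1/2$. We then
apply Lemma \ref{round} to each piece. We obtain discs for which the sum $S$ of the
$t$-th powers of the sizes is at most $C\omega(\mathcal E)^{1+\gamma}$.

Apply Lemma \ref{sard} to each of these discs. Keep the regular discs coming from
$\Theta''$, and repeat with those coming from $\Theta'$. After $N$ rounds the regular
discs contribute at most $2CS$ in total, and the remaining discs contribute at most
$2^{-N}S$. As soon as $2^{-N}S\leq\epsilon^t$, every remaining disc has size at most
$\epsilon$. This proves Proposition \ref{rep}. \qed

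\section*{Appendix}

We first deduce Burguet's theorem. Let $f$ be a surface diffeomorphism and $u=1$. If
$\beta>0$, then by (2) almost every ergodic component of $\mu_1$ has a positive exponent
and positive entropy. By Ruelle's inequality it is of saddle type. Its only invariant
expanding lift is the one carried by the unstable bundle, so $\hat\mu_1=\hat\mu_1^+$.
Moreover $\Lambda_s(\mu_0)=\lambda_1(\mu_0)/r\leq\Lambda_1(f)/r$. Hence (1) gives the
inequality of \cite{Bur}, with one decomposition that works for all $a$.

\medskip
We now show that the threshold is optimal for every $u\geq1$ and $1<r<\infty$. We use
two constructions of Buzzi \cite{Buz}, recalled in \cite{Bur}:
\begin{enumerate}[(A)]
\item a $\Cr$ surface diffeomorphism $g$ with $\htop(g)=0$, and diffeomorphisms
$g_k\to g$ in the $\Cr$ topology with $\htop(g_k)\to\Lambda_1(g)/r>0$;
\item $\Cr$ surface diffeomorphisms $g$ without maximal measure, for which
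$\htop(g)/\Lambda_1(g)$ is arbitrarily close to $1/r$.
\end{enumerate}
Given such a $g$, let $T$ be the product of $u-1$ copies of a hyperbolic automorphism
of $\mathbb T^2$ whose positive exponent exceeds $\Lambda_1(g)$. Put $f=T\times g$. Then
$$\Lambda_{u-1+\varsigma}(f)=\htop(T)+\varsigma\Lambda_1(g)\qquad(0\leq\varsigma\leq1).$$
The product of the Haar measure with an ergodic measure of positive entropy of a surface
diffeomorphism is ergodic and has index $u$.

In case (A), such products give measures $\nu_k$ for $T\times g_k$ with
$h(\nu_k)\to\Lambda_s(f)>\htop(f)$. So (1) is an equality with $\beta=0$, and none of
the coefficients $1,\dots,1,1/r$ in $\Lambda_s$ can be lowered.

In case (B), the map $f$ has no maximal measure, since such a measure would project to a
maximal measure of $g$. Yet $\htop(f)$ is a limit of entropies of ergodic measures of
index $u$, and $\htop(f)=\Lambda_{u-1+\varsigma}(f)$ with $\varsigma$ arbitrarily close
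to $1/r$. So $1/r$ cannot be replaced by a smaller number in Corollary \ref{c2}(a).

\begin{thebibliography}{99}

\bibitem{BB} S. Ben Ovadia and D. Burguet, \emph{Generalized $u$-Gibbs measures for
$C^\infty$ diffeomorphisms}, arXiv:2506.18238.

\bibitem{Bur0} D. Burguet, \emph{Symbolic extensions in intermediate smoothness on
surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{Bur} D. Burguet, \emph{Maximal measure and entropic continuity of Lyapunov
exponents for $\Cr$ surface diffeomorphisms with large entropy}, Ann. Henri Poincar\'e
25 (2024), 1485--1510.

\bibitem{BLT} D. Burguet, G. Liao and Y. Tong, \emph{Entropic continuity of Lyapunov
exponents in arbitrary dimension}, arXiv:2611.34165.

\bibitem{Buz} J. Buzzi, \emph{$C^r$ surface diffeomorphisms with no maximal entropy
measure}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of
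Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022).

\bibitem{DL} A. Delplanque and H. Li, \emph{Strong positive recurrence for strongly
entropy expanding maps}, arXiv:2610.29814.

\bibitem{DO} A. Douady and J. Oesterl\'e, \emph{Dimension de Hausdorff des attracteurs},
C. R. Acad. Sci. Paris 290 (1980).

\bibitem{DF} D. Dragi\v cevi\'c and G. Froyland, \emph{H\"older continuity of Oseledets
splittings for semi-invertible operator cocycles}, Ergodic Theory Dynam. Systems 38
(2018).

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969, \S3.4.

\bibitem{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for
diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem{LY} C. Luo and D. Yang, \emph{Symbolic extension of $\mathcal C^{1,\alpha}$
maps in arbitrary dimensions}, arXiv:2608.05701.

\bibitem{Mis} M. Misiurewicz, \emph{Diffeomorphism without any measure with maximal
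entropy}, Bull. Acad. Polon. Sci. 21 (1973).

\bibitem{New1} S. Newhouse, \emph{Entropy and volume}, Ergodic Theory Dynam. Systems
8$^*$ (1988).

\bibitem{New2} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129
(1989).

\bibitem{Prz} F. Przytycki, \emph{An upper estimation for topological entropy of
diffeomorphisms}, Invent. Math. 59 (1980).

\bibitem{Yom1} Y. Yomdin, \emph{The geometry of critical and near-critical values of
differentiable mappings}, Math. Ann. 264 (1983).

\bibitem{Yom2} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
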